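\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Phase portrait of the critical heat equation]{The global phase portrait of the radial energy-critical nonlinear heat equation in dimensions $d\geq6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the set of all radial finite-energy data that generate global solutions of the energy-critical nonlinear heat equation in dimensions $d\geq6$. This set is the closure of the basin of attraction of zero. Its boundary is the disjoint union of two contractible topological manifolds of each codimension $N\geq1$, and those of codimension $N$ consist exactly of the data that develop a tower of $N$ bubbles. Each of these manifolds is a global graph: every $N$-dimensional Markov family through a dissipating datum contains exactly one $N$-bubble datum of each sign. No smallness, closeness to a tower, or a priori bound is assumed. The main ingredient is an oscillation theorem for the difference between a bubble tower and any other global solution. Without symmetry, and for all $d\geq3$, we prove that a solution lying strictly between two global solutions tends to zero. Consequently, a generic solution either dissipates or blows up in finite time.
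\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the energy-critical nonlinear heat equation
\begin{equation}\tag{NLH}\label{NLH}
 u_t=\Delta u+|u|^{p-1}u,\qquad p=\frac{d+2}{d-2},\qquad (t,x)\in[0,T_+)\times\R^d,
\end{equation}
with data $u_0\in\dot H^1(\R^d)$, $d\geq3$. It is the gradient flow of
\[
 E(u)=\int_{\R^d}\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big)dx,
\]
and its nonzero radial stationary solutions of finite energy are $\pm W_\lambda$, where
\[
 W(r)=\Big(1+\frac{r^2}{d(d-2)}\Big)^{-\frac{d-2}2},\qquad W_\lambda(r)=\lambda^{-\frac{d-2}2}W(r/\lambda).
\]

For $d\geq6$, the possible behaviors of an individual $\dot H^1$-bounded radial solution are now known. Starting from the soliton resolution of Aryan \cite{Aryan}, K.~Kim and Merle \cite{KM} ($d\geq7$) and Jeong and T.~Kim \cite{JK} ($d=6$) showed that such a solution is global and approaches a tower of bubbles with alternating signs, and they computed the scales. Towers of every height exist \cite{dPMW,JK}.

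These results do not say which data lead to which behavior, how many data produce a given number of bubbles, or how the behaviors fit together in the phase space. Near a single bubble, such questions are answered by the trichotomies of Collot, Merle, and Rapha\"el \cite{CMR} and Harada \cite{Harada}. Here we answer them in the whole radial energy space.

\subsection{The radial phase portrait}
Let $X$ be the space of radial functions in $\dot H^1(\R^d)$, with norm $\|h\|=\|\nabla h\|_{L^2}$. Let $\G\subset X$ be the set of data with $T_+=\infty$. We say that a solution \emph{dissipates} if it is global and $\|u(t)\|\to0$, and we denote by $\M_0\subset X$ the set of dissipating data. For $N\geq1$ and $\sigma\in\{+,-\}$, let $\M_N^\sigma$ be the set of $u_0\in\G$ such that, for some scales $\lambda_j(t)>0$,
\begin{equation}\label{tower}
 \Big\|u(t)-\sigma\sum_{j=1}^N(-1)^{N-j}W_{\lambda_j(t)}\Big\|+\sum_{j=2}^N\frac{\lambda_j(t)}{\lambda_{j-1}(t)}\to0\quad\text{as}\quad t\to\infty .
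\end{equation}
Thus $\sigma$ is the sign of the \emph{innermost} bubble. We write $\M_N=\M_N^+\cup\M_N^-$.

\begin{thm}[Phase portrait]\label{thm:portrait}
Let $d\geq6$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $u_0\in\G$ satisfies $\sup_{t\geq0}\|u(t)\|\leq C(\|u_0\|)$. The set $\M_0$ is open, and
\[
 \G=\overline{\M_0}=\M_0\sqcup\bigsqcup_{N\geq1}\big(\M_N^+\sqcup\M_N^-\big).
\]
\item For $N\geq1$, each $\M_N^\sigma$ is a nonempty contractible topological submanifold of $X$ of codimension $N$. More precisely, it is the graph of a continuous $\R^N$-valued map defined on an open subset of a closed subspace of codimension $N$.
\item For $N\geq1$, we have $\overline{\M_N^\sigma}=\M_N^\sigma\cup\bigcup_{K>N}\M_K$.
\end{enumerate}
\end{thm}

The strata are graphs in an explicit and large class of directions. For $h\in C(0,\infty)$, write $h\in\A_m^\sigma$ if there are $0<r_1<\dots<r_m$ with
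\[
 \sigma(-1)^{i-1}h(r_i)>0,\qquad 1\leq i\leq m .
\]
For $h\not\equiv0$, the number of sign changes is $z(h)=\sup\{m-1:h\in\A_m^+\cup\A_m^-\}$; we set $z(0)=0$. We call linearly independent functions $\varphi_1,\dots,\varphi_N\in X$ a \emph{Markov system} if, for each $k\leq N$, every element of $V_k=\operatorname{span}(\varphi_1,\dots,\varphi_k)$ has at most $k-1$ sign changes. Nonnegative bumps supported in disjoint intervals form a Markov system, and so do the functions $r^{2(j-1)}e^{-r^2}$.

\begin{thm}[Existence and uniqueness of bubble towers]\label{thm:slices}
Let $d\geq6$ and $N\geq1$, and let $V$ be the span of a Markov system of length $N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $v\in\M_0$ and each sign $\sigma$, the slice $v+V$ contains exactly one point $\Gamma^\sigma(v)$ of $\M_N^\sigma$. It contains no point of $\M_K$ with $K>N$.
\item The map $\Gamma^\sigma:\M_0\to\M_N^\sigma$ is continuous and surjective.
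\item For $v\in\M_0$, the set $\G\cap(v+V)$ is compact. Its part in $\M_0$ is homeomorphic to $\R^N$, and its part in $\M_k^\sigma$ is homeomorphic to $\R^{N-k}$ for $1\leq k\leq N$.
\end{enumerate}
\end{thm}

Both theorems rest on the following extremal property of towers.

\begin{thm}[Oscillation theorem]\label{thm:osc}
Let $d\geq6$, $N\geq1$, $u_0\in\M_N^\sigma$, and $v_0\in\G\setminus\{u_0\}$. Then $u_0-v_0\in\A_N^\sigma$. In particular, $z(u_0-v_0)\geq N-1$. If also $v_0\in\M_N^\sigma$, then $z(u_0-v_0)\geq N$.
\end{thm}

\subsection{Sharp thresholds without symmetry}
The uniqueness statement in codimension one has a counterpart that needs no symmetry, no sign condition, and no restriction on the dimension.

\begin{thm}[Sharp thresholds]\label{thm:nonradial}
Let $d\geq3$, and let $u_0^1\leq u_0^2\leq u_0^3$ be three distinct elements of $\dot H^1(\R^d)$. If the solutions with data $u_0^1$ and $u_0^3$ are global, then the solution with datum $u_0^2$ dissipates.

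Consequently, a line in a nonnegative direction contains at most two data whose solutions are global and do not dissipate, and the set of all such data is meagre in $\dot H^1(\R^d)$.
\end{thm}

\subsection{Discussion of the results}

\begin{rem}[Consequences]
Let $d\geq6$.
\begin{enumerate}[label=(\alph*)]
\item Any radial dissipating datum can be modified inside any prescribed annulus so as to produce exactly $N$ bubbles. Starting from the far tail of a given $q\in X$, which is small, we recover the towers with prescribed tail of \cite[Theorem~1.3]{JK}, now for all $d\geq6$ and with uniqueness in each slice.
\item Up to sign, there is exactly one polynomial $P$ of degree less than $N$ such that $P(|x|^2)e^{-|x|^2}$ produces $N$ bubbles.
\item The number of bubbles of $u_0\in\partial\G$ is given by a formula involving only data at time zero:
\[
 N=1+\min\{z(u_0-v_0):v_0\in\M_0\}.
\]
In particular, $N\leq z(u_0)+1$, and this is sharp by (b).
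\item If $u_0\in\M_N$ and $\varphi\in X\setminus\{0\}$ has at most $N-2$ sign changes, then the solution with datum $u_0+\varphi$ blows up in finite time, whatever the size of $\varphi$.
\end{enumerate}
\end{rem}

\begin{rem}[Method and earlier work]
The constructions in \cite{dPMW} (gluing, with a finite-codimensional stability statement) and \cite{JK} (shooting) start near a well-separated tower. We use neither technique, and we do not use the scale laws of \cite{KM,JK}.

The use of sign changes goes back to Sturm; see \cite{Matano,Angenent}. For scalar equations on a bounded interval, the link between zero numbers and the stable manifold of a hyperbolic equilibrium is due to Brunovsk\'y and Fiedler \cite{BF}. Cell decompositions with two cells in each dimension appear in the work of Fiedler and Rocha on global attractors \cite{FR}. For subcritical superlinear problems on bounded domains, the boundary of the basin of zero and the set of global solutions were studied in \cite{AB,CDW}. Our theorems are modeled on this picture. The new difficulty is that towers are not equilibria, their orbits are not precompact, and their $N$ instabilities act on widely separated time scales. For nonnegative solutions, sharp thresholds are classical and rest on the convexity of the nonlinearity \cite{Lions,PQ,QS}, which is lost in Theorem~\ref{thm:nonradial}.
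\end{rem}

\begin{rem}[Finite-time blow-up]
Miura, Takahashi, and Zhou \cite{MTZ} proved, without symmetry, that the energy tends to $-\infty$ at any finite-time blow-up when $d\geq6$, and that blow-up is of type I when $d\geq7$. Together with Lemma~\ref{lem:levine}, their result shows that $\G$ is closed, and also that the set of global data is closed in $\dot H^1(\R^d)$. Hence, for $d\geq6$, the meagre set in Theorem~\ref{thm:nonradial} is closed and nowhere dense. We do not use \cite{MTZ} outside this remark.
\end{rem}

\begin{rem}[Scope]
The assumption $d\geq6$ in Theorem~\ref{thm:portrait} is necessary, since there are no radial towers with $N\geq2$ for $d\in\{3,4,5\}$ \cite{Kim}. We prove that the strata are continuous graphs and make no claim about their differentiability.
\end{rem}

\subsection{Statement of the classification}
We use the following result, which combines \cite[Theorem~1.1]{Aryan}, \cite[Theorem~1.2]{KM}, and the classification theorem for \eqref{NLH} in \cite{JK}.

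\begin{prop}[\cite{Aryan,KM,JK}]\label{prop:class}
Let $d\geq6$, and let $u$ be a radial solution with $\sup_{t<T_+}\|u(t)\|<\infty$. Then $T_+=\infty$. Either $u$ dissipates, or \eqref{tower} holds for some $N\geq1$, some sign $\sigma$, and continuous scales satisfying $\lambda_1(t)/\sqrt t\to0$.
\end{prop}

\subsection{Strategy of the proof}
In Section~\ref{sec:apriori}, a weighted energy identity gives a uniform bound for radial solutions whose energy stays nonnegative. It follows that the set of data with at least $N$ bubbles is closed, and that the sign $\sigma$ is locally constant on $\M_N$.

Section~\ref{sec:osc} proves Theorem~\ref{thm:osc}. The difference $w$ between a tower and another global solution satisfies a linear equation. If the two solutions share a bubble and $w$ has one sign near it, then $w$ grows exponentially there, which cannot last forever. The problem is to obtain the right sign at all $N$ bubbles \emph{at the same time}, although $w$ may be far smaller than every error term in the decomposition \eqref{tower}. We prove a Harnack inequality for solutions with a bounded number of sign changes. It transports the size of $w$ between scales at a polynomial cost, which exponential growth always beats. This lets us choose nested time intervals, one for each bubble, from the outside in.

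Section~\ref{sec:portrait} is an induction on $N$. In an $N$-dimensional slice, $\M_{N-1}^\pm$ consists of bounded curves whose ends must lie in $\M_N$. Theorem~\ref{thm:osc} leaves room for only two ends, one of each sign. A continuity argument along the flow then shows that every $N$-bubble datum is such an end.

Section~\ref{sec:nonradial} proves Theorem~\ref{thm:nonradial}. Near a bubble of the middle solution, one of the two gaps grows exponentially while the other decays at most polynomially. Their product therefore cannot stay bounded.

\section{Notation and preliminaries}

\subsection{Notation}
We write
\[
 a=\tfrac{d-2}2,\qquad f(u)=|u|^{p-1}u,\qquad h_\lambda=\lambda^{-a}h(\cdot/\lambda),
\]
so that $a(p-1)=2$. The norm $\|h\|=\|\nabla h\|_{L^2}$ is also used for nonradial functions, and $(\cdot,\cdot)$ is the $L^2$ inner product. For $h\in X$ we have $r^a|h(r)|\lesssim\|h\|$. In particular, $\A_m^\sigma\cap X$ is open in $X$.

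\subsection{Cauchy theory and stationary solutions}
We use the following standard facts; see \cite{Weissler,BC,CMR,QS}. Each $u_0\in\dot H^1$ generates a unique maximal solution $u\in C([0,T_+);\dot H^1)$. It is classical and bounded on compact subintervals of $(0,T_+)$, and $\|u(t)\|_{L^\infty}$ is unbounded near $T_+$ if $T_+<\infty$. If $u_0$ is also bounded and continuous, so is $u$ up to $t=0$. The map $(t,u_0)\mapsto u(t)$ is continuous and has an open domain. The comparison principle holds, and
\begin{equation}\label{energy}
 E(u(t_2))+\int_{t_1}^{t_2}\|u_t\|_{L^2}^2dt=E(u(t_1)).
\end{equation}
There is $\delta_0>0$ such that every datum with $\|u_0\|\leq\delta_0$ dissipates and satisfies $\|u(t)\|\lesssim\|u_0\|$. Hence the set of dissipating data is open.

A stationary solution $Q\in\dot H^1$ is bounded and $C^2$. The same is true of its Kelvin transform, so $|x|^{d-2}Q(x)$ has a limit at infinity. If $Q\neq0$, then
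\[
 \int(|\nabla Q|^2-f'(Q)Q^2)=(1-p)\|Q\|^2<0.
\]
Since $C_c^\infty(\R^d\setminus\{0\})$ is dense in $\dot H^1$, there are $R>2$, $e_0>0$, and $\phi$ with
\begin{equation}\label{unstable}
 \Delta\phi+f'(Q)\phi=e_0\phi,\quad 0<\phi\leq1\quad\text{in }\{R^{-1}<|x|<R\},
\end{equation}
and $\phi=0$ on the boundary of this annulus.

\subsection{Sign changes}
We need Sturm's theorem in an oriented form. The proof follows \cite{Matano}.

\begin{lem}\label{lem:sturm}
Let $u,v$ be radial solutions on $[0,T]$, and let $w=u-v$. If $w(T)\in\A_m^\sigma$, then $w(0)\in\A_m^\sigma$. In particular, $z(w(t))$ is nonincreasing.
\end{lem}

\begin{proof}
Suppose first that the data are bounded and continuous. Then $w_t=\Delta w+cw$ with $c$ bounded, and $w\to0$ as $r\to\infty$, uniformly on $[0,T]$. By the maximum principle, every component of $\{w\neq0\}$ in $[0,T]\times[0,\infty)$ meets $\{t=0\}$. Join each of the $m$ alternation points at time $T$ to $\{t=0\}$ by a path in its component. Consecutive paths are disjoint, so their endpoints have the same order. Thus $w(0)\in\A_m^\sigma$.

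In general, compose both data with $r\mapsto\max\{r,1/n\}$. The new data are bounded and converge in $X$ to the original ones. If $w(0)\notin\A_m^\sigma$, the same holds for the new differences at time $0$, hence at time $T$. Since $\A_m^\sigma\cap X$ is open, $w(T)\notin\A_m^\sigma$.
\end{proof}

The next inequality is proved in Appendix~\ref{app}. It does not require $w$ to have a sign.

\begin{lem}[Harnack inequality with a bounded number of sign changes]\label{lem:harnack}
Let $n_0,M\geq0$. Let $K\subset(0,\infty)^2$ be compact, and let $K'\subset(0,\infty)^2$ be an open set containing a point whose time coordinate is larger than that of every point of $K$. There is $C=C(d,n_0,M,K,K')$ such that
\[
 \sup_K|w|\leq C\sup_{K'}|w|
\]
for every classical solution $w(t,r)$ on $(0,\infty)^2$ of
\begin{equation}\label{linear}
 w_t=w_{rr}+\tfrac{d-1}rw_r+c(t,r)w,\qquad |c|\leq Mr^{-2},
\end{equation}
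that satisfies $z(w(t))\leq n_0$ for all $t>0$.
\end{lem}

\section{A priori estimate and compactness}\label{sec:apriori}

\subsection{A priori estimate}
We first adapt Levine's concavity argument \cite{Levine} to data that need not be in $L^2$. Given $\eta>0$, let $v$ be the part of $u_0$ outside a large ball, smoothly cut off, so that $\|v\|\leq\eta$ and $u_0-v\in L^2$. By \eqref{energy}, $y(t)=\|u(t)-v\|_{L^2}^2$ is finite. With $P=\int|u|^{p+1}$, we have
\begin{equation}\label{virial}
 \tfrac12y'=(u_t,u-v)=-\|u\|^2+P+O\big(\eta\|u\|+\eta P^{\frac p{p+1}}\big).
\end{equation}

\begin{lem}\label{lem:levine}
Let $d\geq3$. Every global solution satisfies $E(u(t))\geq0$ for all $t$.
\end{lem}

\begin{proof}
Otherwise, after a time shift, $E(u_0)=-\delta<0$. Fix $\nu\in(2,p+1)$ and write
\[
 -\|u\|^2+P=-\nu E(u)+(\tfrac\nu2-1)\|u\|^2+(1-\tfrac\nu{p+1})P.
\]
For small $\eta$, Young's inequality and \eqref{virial} give $\frac12y'\geq\delta+\nu D$, where $D(t)=\int_0^t\|u_t\|_{L^2}^2$. Thus $y\to\infty$. The function $Y=\int_0^ty$ satisfies
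\[
 (Y'-y(0))^2\leq4YD\leq\tfrac2\nu YY''.
\]
Hence $YY''\geq(1+\eps)(Y')^2$ for some $\eps>0$ and all large $t$. Then $Y^{-\eps}$ is positive, concave, and strictly decreasing on a half-line, which is impossible.
\end{proof}

Fix a smooth function $\zeta$ on $\R$ that is positive on $(1,2)$, vanishes elsewhere, and has integral $1$. For $T>0$ and $x_0\in\R^d$, set
\[
 \omega_{T,x_0}(t,x)=\frac1{r^2}\zeta\Big(\frac{T-t}{r^2}\Big),\qquad r=|x-x_0|.
\]
The next proposition combines the two identities used by Giga and Kohn \cite{GK}, with a weight that treats all scales at once.

\begin{prop}[A priori estimate]\label{prop:apriori}
Let $d\geq3$, and suppose that $E(u(t))\geq0$ on $[0,T_+)$. Then, for all $T\in(0,T_+)$ and $x_0\in\R^d$,
\begin{equation}\label{apriori}
 \int\frac{u(T,x)^2}{|x-x_0|^2}dx+\int_0^T\!\!\int\omega_{T,x_0}\big(|\nabla u|^2+|u|^{p+1}\big)dxdt\lesssim\|u_0\|^2 .
\end{equation}
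If $d\geq6$ and $u$ is radial, then $\sup_{t<T_+}\|u(t)\|\leq C(\|u_0\|)$, where $C(\cdot)$ is nondecreasing.
\end{prop}

\begin{proof}
Write $\omega=\omega_{T,x_0}$, $L=\|u_0\|$, and
\[
 H^2=\int\frac{u(T)^2}{r^2},\qquad I=\int_0^T\!\!\int\omega|\nabla u|^2,\qquad J=\int_0^T\!\!\int\omega|u|^{p+1}.
\]
These are finite, since $u$ is $C^1$ near $(T,x_0)$. Extend $u$ by $u(t)=u_0$ for $t<0$, and let $k(x)=\int_0^Tu_t^2dt$. By \eqref{energy}, $\int k\leq L^2/2$. On the support of $\omega$ we have
\begin{equation}\label{frozen}
 |u(t,x)-u(T,x)|^2\leq2r^2k(x).
\end{equation}
For $r>0$, we also have
\begin{equation}\label{weight}
 \int_\R\omega\,dt=1,\qquad \int_\R\nabla\omega\,dt=0,\qquad\int_\R\Delta\omega\,dt=0,\qquad\int_\R|\nabla^i\omega|\,dt\lesssim r^{-i}\quad(i=1,2).
\end{equation}

\textbf{Step 1.} Let $\bar u=\int_\R\omega u\,dt$. By \eqref{frozen} and \eqref{weight}, $|\bar u-u(T)|^2\leq2r^2k$ and
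\[
 |\nabla\bar u|^2=\Big|\int_\R\omega\nabla u\,dt+\int_\R\nabla\omega\,(u-u(T))\,dt\Big|^2\lesssim\int_\R\omega|\nabla u|^2dt+k.
\]
Hardy's inequality for $\bar u$ gives $H\lesssim\sqrt I+L$.

\textbf{Step 2.} Let $m(t,x)=\int_t^T\omega(t',x)dt'$. Then $0\leq m\leq1$, $|\nabla m|^2\lesssim\omega$, and $m(t,\cdot)$ is supported in $\{r^2\leq T-t\}$. If $e$ is the energy density, then
\[
 \frac d{dt}\int me=-\int\omega e-\int mu_t^2-\int u_t\nabla m\cdot\nabla u.
\]
Integrating over $(0,T)$, we obtain
\begin{equation}\label{step2}
 \tfrac12I-\tfrac1{p+1}J\leq\tfrac12L^2+CL\sqrt I.
\end{equation}

\textbf{Step 3.} Testing \eqref{NLH} against $\omega u$ gives
\[
 J-I=\int_0^T\!\!\int\omega uu_t-\frac12\int_0^T\!\!\int u^2\Delta\omega .
\]
By \eqref{frozen}, $\int_\R\omega^2u^2dt\lesssim r^{-2}u(T)^2+k$. Hence the first term is $O(L(H+L))$. By \eqref{weight},
\[
 \int_0^T\!\!\int u^2\Delta\omega=\int_\R\int\big(u^2-u(T)^2\big)\Delta\omega-\int_{-\infty}^0\int u_0^2\Delta\omega .
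\]
This is also $O(L(H+L))$, by \eqref{frozen} and Hardy's inequality for $u_0$. Therefore $|J-I|\lesssim L(\sqrt I+L)$. With \eqref{step2}, this yields $I\lesssim L^2$, and \eqref{apriori} follows.

\textbf{Step 4.} If $u$ is radial, take $x_0=0$. Integrating $\partial_r(u^2)$ from infinity gives $r^{2a}u(T,r)^2\lesssim H\|u(T)\|$. Consequently,
\[
 \|u(T)\|^2\leq2E(u_0)+\int|u(T)|^{p+1}\leq L^2+CH^2\big(H\|u(T)\|\big)^{\frac{p-1}2}.
\]
Since $(p-1)/2<2$, the last assertion follows.
\end{proof}

Let $d\geq6$. By Lemma~\ref{lem:levine} and Propositions~\ref{prop:apriori} and~\ref{prop:class}, a radial solution is global if and only if its energy stays nonnegative. In that case it is bounded, and its datum lies in exactly one of the sets $\M_0,\M_N^\sigma$. On $\M_N$, the energy decreases to $NE(W)$. Hence, for $N\geq0$,
\begin{equation}\label{GN}
 \G_N\coloneqq\bigcup_{K\geq N}\M_K=\{u_0\in X:E(u(t))\geq NE(W)\text{ for all }t<T_+\}.
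\end{equation}
By continuity of the flow, \emph{each $\G_N$ is closed}. Note that $\G_0=\G$.

\subsection{Stationary limits}

\begin{lem}\label{lem:limit}
Let $d\geq3$. Let $u^n$ be global solutions with bounded initial data in $\dot H^1$, and let $t_n\geq0$ satisfy $\int_{t_n}^\infty\|u^n_t\|_{L^2}^2dt\to0$. For arbitrary $x_n\in\R^d$ and $\rho_n>0$, set
\[
 U_n(s,y)=\rho_n^au^n(t_n+\rho_n^2s,x_n+\rho_ny).
\]
Along a subsequence, $U_n(s)$ converges in $L^2_\loc$, locally uniformly in $s\geq0$, to a stationary solution $Q\in\dot H^1$. If $d\geq6$, the $u^n$ are radial, and $x_n=0$, then $Q\in\{0,\pm W_\mu:\mu>0\}$ and the convergence is locally uniform on $[0,\infty)\times(0,\infty)$.
\end{lem}

\begin{proof}
We have $\partial_sU_n\to0$ in $L^2((0,\infty)\times\R^d)$. The estimate \eqref{apriori} is scale invariant, and the sets $\{\omega_{T,x_0}>0\}$ cover $(0,\infty)\times\R^d$. Hence $U_n$ is bounded in $H^1_\loc\cap L^{p+1}_\loc$ of this region. A subsequence converges in $L^2_\loc\cap L^p_\loc$ to a time-independent weak solution $Q$. The convergence holds at each $s\geq0$, because $\|U_n(s)-U_n(s')\|_{L^2}\leq o(1)|s-s'|^{1/2}$.

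Since $\int_0^T\omega_{T,0}\,ds=1$ for $2|y|^2\leq T$, passing to the limit in \eqref{apriori} and letting $T\to\infty$ shows that $Q\in\dot H^1$. In the radial case, the functions $U_n(s)$ are bounded in $X$, hence equicontinuous on compact subsets of $(0,\infty)$.
\end{proof}

\begin{lem}[Stability of the sign]\label{lem:sign}
Let $d\geq6$ and $N\geq1$. Every $u_0\in\M_N^\sigma$ has a neighborhood disjoint from $\M_N^{-\sigma}$.
\end{lem}

\begin{proof}
Suppose that $u_0^n\in\M_N^{-\sigma}$ and $u_0^n\to u_0$. Choose $t_n\to\infty$ so slowly that $\|u^n(t_n)-u(t_n)\|\to0$. Then $E(u^n(t_n))\to NE(W)$, so $\int_{t_n}^\infty\|u_t^n\|_{L^2}^2\to0$. Let $q_*=\max_rr^aW(r)$. Say that $h$ \emph{alternates at level $\ell$} if there are $r_1<\dots<r_N$ with
\[
 \sigma(-1)^{i-1}r_i^ah(r_i)>\ell q_*,\qquad1\leq i\leq N.
\]

We claim that, for large $n$ and all $t\geq t_n$, if $u^n(t)$ alternates at level $\frac14$, then it alternates at level $\frac34$. Otherwise, take a sequence of counterexamples and apply Lemma~\ref{lem:limit} at each of the $N$ radii $r_i$. The $i$-th limit is $\sigma(-1)^{i-1}W_{\mu_i}$ for some $\mu_i>0$. For large $n$, we can therefore move $r_i$, without crossing a zero of $u^n(t)$, to a point where the level $\frac34$ is exceeded. This preserves the order of the points and gives a contradiction.

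Fix a large $n$. By the claim, the set of $t\geq t_n$ at which $u^n(t)$ alternates at level $\frac12$ is open and closed in $[t_n,\infty)$. It contains $t_n$, so it contains every $t\geq t_n$. But for large $t$, the set $\{r^a|u^n(t)|>q_*/2\}$ lies in $N$ separated intervals on which $u^n(t)$ has the signs $-\sigma,\sigma,\dots$, in this order. This is a contradiction.
\end{proof}

\section{Oscillation of differences}\label{sec:osc}

In this section we prove Theorem~\ref{thm:osc}. Let $u$ and $v$ be the solutions with data $u_0\in\M_N^\sigma$ and $v_0\in\G\setminus\{u_0\}$, and set
\[
 w=u-v,\qquad\iota_j=\sigma(-1)^{N-j}.
\]
We take the scales $\lambda_j(t)$ of $u$ from Proposition~\ref{prop:class}. If $z(w(0))=\infty$, there is nothing to prove, so assume that $n_0=z(w(0))<\infty$. Then $z(w(t))\leq n_0$ by Lemma~\ref{lem:sturm}. Since $u$ and $v$ are bounded in $X$, the function $w$ solves \eqref{linear} with
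\[
 c=\int_0^1f'(v+\theta w)\,d\theta=O(r^{-2}).
\]
Thus Lemma~\ref{lem:harnack} applies to $w$ and to its rescalings and time translates. Constants in this section may depend on $u$ and $v$.

\subsection{Amplitudes}
Define
\[
 A(t,\rho)=\rho^a\sup\big\{|w(t',r)|:t\leq t'\leq t+\rho^2,\ \rho\leq r\leq2\rho\big\}.
\]
This function is bounded. It is positive for $t>0$, by Lemma~\ref{lem:harnack} and the fact that $w(t)\not\equiv0$ for small $t$.

\begin{lem}[Transport between scales]\label{lem:transport}
There is $\kappa>0$ such that, if $t\geq\rho^2$ and $t'-t\geq20\max\{\rho,\rho'\}^2$, then
\begin{equation}\label{transport}
 A(t,\rho)\leq\Big(\frac{t'-t}{\rho\rho'}\Big)^\kappa A(t',\rho').
\end{equation}
\end{lem}

\begin{proof}
Lemma~\ref{lem:harnack} and scaling give $A(t,\rho)\leq CA(t+\theta\rho^2,\tilde\rho)$ whenever $t\geq\rho^2$, $\theta\in[4,20]$, and $\tilde\rho\in[\rho/2,2\rho]$. The constant is uniform because, after rescaling, each target box contains one of finitely many fixed open boxes. The new pair again satisfies $t+\theta\rho^2\geq\tilde\rho^2$.

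Let $R_*^2=(t'-t)/20$. Double the radius until it reaches $R_*$, and then halve it until it reaches $\rho'$, shortening the last move in each direction. Take $\theta=4$ in all steps except the one starting from $R_*$. These steps use less than $7R_*^2$ of the time, so the remaining step can be adjusted to end exactly at time $t'$. The number of steps is $O(\log((t'-t)/(\rho\rho')))$.
\end{proof}

The scales vary slowly on their own time scales: for every $S>0$,
\begin{equation}\label{slow}
 \sup_{0\leq s\leq S}\Big|\frac{\lambda_j(t+s\lambda_j(t)^2)}{\lambda_j(t)}-1\Big|\to0\quad\text{as}\quad t\to\infty.
\end{equation}
Indeed, by Lemma~\ref{lem:limit} and \eqref{tower}, the solution $u$ rescaled at $(t,\lambda_j(t))$ converges to $\iota_jW$ for all $s\in[0,S]$. If \eqref{slow} failed, then by continuity the ratio would equal a fixed $\mu\neq1$ along a sequence of times, and \eqref{tower} would give the limit $\iota_jW_\mu$ instead.

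Set $B_j(t)=A(t,\lambda_j(t))$. Given $S>10$, call $t$ a \emph{$j$-regular time} if
\[
 B_j\big(t+S\lambda_j(t)^2\big)\leq2B_j(t).
\]

\begin{lem}[Sign at regular times]\label{lem:regular}
If $S$ is large enough, the following holds. Let $t_n\to\infty$ be $j$-regular times, and set $\rho_n=\lambda_j(t_n)$. Along a subsequence,
\[
 w_n(s,y)=B_j(t_n)^{-1}\rho_n^aw(t_n+\rho_n^2s,\rho_ny)
\]
converges locally uniformly on $(-1,S)\times(0,\infty)$ to a limit $w_\infty$, and $\iota_jw_\infty(s_0,y_0)>0$ for some $s_0\in[0,S)$ and $y_0>0$.
\end{lem}

\begin{proof}
Since $t_n/\rho_n^2\to\infty$, the function $w_n$ is defined for $s>-1$. By regularity and \eqref{slow}, $|w_n|\leq3$ on $(S,S+\frac12)\times(\frac54,\frac74)$ for large $n$. By Lemma~\ref{lem:harnack}, $w_n$ is locally bounded on $(-1,S)\times(0,\infty)$, and interior estimates give a convergent subsequence. We have $\max_{[0,1]\times[1,2]}|w_n|=1$. Two more applications of Lemma~\ref{lem:harnack} give
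\begin{equation}\label{twosided}
 \max_{[2,3]\times[1,2]}|w_\infty|\geq c_1,\qquad|w_\infty(S-1,1)|\leq C_1,
\end{equation}
with $c_1,C_1>0$ independent of $S$.

By Lemma~\ref{lem:limit}, we may assume that the corresponding rescalings of $u$ and $v$ converge, for $s\geq0$, to $\iota_jW$ and to some $Q\in\{0,\pm W_\mu\}$. We may also assume that $B_j(t_n)\to b\geq0$. Then $bw_\infty=\iota_jW-Q$ for $s\geq0$.

If $Q\neq\iota_jW$, then $b>0$. Since $\|Q\|_{L^{p+1}}\leq\|W\|_{L^{p+1}}$, the inequality $W\leq\iota_jQ$ cannot hold everywhere. Hence $\iota_jw_\infty>0$ somewhere.

If $Q=\iota_jW$, then $\partial_sw_\infty=\Delta w_\infty+f'(W)w_\infty$ for $0<s<S$ and $y>0$. Suppose that $\iota_jw_\infty\leq0$ there, so that $|w_\infty|$ is a nonnegative solution. Take $R,e_0,\phi$ from \eqref{unstable} for $W$. By \eqref{twosided} and the classical Harnack inequality, $|w_\infty(4,\cdot)|\geq c_2$ on $[R^{-1},R]$, with $c_2>0$ independent of $S$. By comparison,
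\[
 C_1\geq|w_\infty(S-1,1)|\geq c_2e^{e_0(S-5)}\phi(1).
\]
This is false if $S$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:osc}}
Fix $S$ as in Lemma~\ref{lem:regular}. Given $j$-regular times $t_n^j\to\infty$, that lemma provides a subsequence, $y_j>0$, $s_j\geq0$, and $\eps_j\in(0,S-s_j)$ such that, for large $n$,
\begin{equation}\label{window}
 \iota_jw\big(t,y_j\lambda_j(t_n^j)\big)>0\quad\text{for all}\quad t\in I_n^j\coloneqq t_n^j+\lambda_j(t_n^j)^2[s_j,s_j+\eps_j].
\end{equation}
We choose these times so that $I_n^1\supset I_n^2\supset\dots\supset I_n^N$.

\textbf{Step 1.} The function $B_1$ is positive and bounded. It therefore cannot double at every step of a sequence $\tau^{i+1}=\tau^i+S\lambda_1(\tau^i)^2$. Hence there are arbitrarily large $1$-regular times, and they give the intervals $I_n^1$.

\textbf{Step 2.} Let $j\geq2$, and suppose that the intervals $I_n^{j-1}$ have been chosen. We suppress $n$ and write
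\[
 \rho=\lambda_{j-1}(t_n^{j-1}),\qquad b=B_{j-1}(t_n^{j-1}),\qquad I_n^{j-1}=[\tau,\tau+\eps\rho^2],\qquad\eta=\sqrt\eps/15,
\]
where $\eps=\eps_{j-1}$. The limit in Lemma~\ref{lem:regular} is locally bounded and does not vanish at $(s_{j-1},y_{j-1})$. With Lemma~\ref{lem:harnack}, this gives
\[
 A\big(\tau+\tfrac18\eps\rho^2,\eta\rho\big)\gtrsim b,\qquad A\big(\tau+\tfrac78\eps\rho^2,\eta\rho\big)\lesssim b,
\]
uniformly in $n$. Let $I'=[\tau+\frac14\eps\rho^2,\tau+\frac34\eps\rho^2]$. By \eqref{tower} and \eqref{slow}, $\sup_{I'}\lambda_j/\rho\to0$ as $n\to\infty$. Applying \eqref{transport} twice, we obtain
\begin{equation}\label{sandwich}
 b\Big(\frac{\lambda_j(t)}\rho\Big)^\kappa\lesssim B_j(t)\lesssim b\Big(\frac\rho{\lambda_j(t)}\Big)^\kappa,\qquad t\in I'.
\end{equation}

Let $\tau^0$ be the left endpoint of $I'$, and set $\tau^{i+1}=\tau^i+S\lambda_j(\tau^i)^2$. Let $m$ be the last index with $\tau^m\in I'$. Write $\mu_i=\lambda_j(\tau^i)/\rho$ and $\mu_*=\max_{i\leq m}\mu_i$. Then $(m+1)S\mu_*^2\geq\eps/2$. In particular, $m\to\infty$ as $n\to\infty$. By \eqref{slow}, $\mu_0,\mu_m\geq\mu_*e^{-o(m)}$. If none of the times $\tau^0,\dots,\tau^m$ were $j$-regular, \eqref{sandwich} would give
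\[
 2^m\leq\frac{B_j(\tau^m)}{B_j(\tau^0)}\lesssim(\mu_0\mu_m)^{-\kappa}\lesssim(m+1)^\kappa e^{o(m)},
\]
which is false for large $n$. Hence there is a $j$-regular time $t_n^j\in I'$. Since $\lambda_j(t_n^j)/\rho\to0$, the resulting interval $I_n^j$ lies in $I_n^{j-1}$ for large $n$.

\textbf{Step 3.} Take $n$ large and $t\in I_n^N$. By \eqref{slow}, the radius $r_j=y_j\lambda_j(t_n^j)$ is comparable to $\lambda_j(t)$, so $r_N<\dots<r_1$. By \eqref{window}, $\iota_jw(t,r_j)>0$ for all $j$. Since $\iota_N=\sigma$, this means that $w(t)\in\A_N^\sigma$. Lemma~\ref{lem:sturm} gives $w(0)\in\A_N^\sigma$.

If also $v_0\in\M_N^\sigma$, exchanging $u$ and $v$ gives $w(0)\in\A_N^{-\sigma}$. The first points of the two alternating sequences are distinct. Adding the smaller one to the other sequence gives $N+1$ alternating points, so $z(w(0))\geq N$. \qed

\section{The phase portrait}\label{sec:portrait}

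Let $d\geq6$. We begin with two facts about slices. Let $V$ be the span of a Markov system of length $N$. Theorem~\ref{thm:osc} gives:
\begin{itemize}
\item[(R)] If a slice $v+V$ contains at least two points of $\G$, then it is disjoint from $\G_{N+1}$ and contains at most one point of each of $\M_N^+$ and $\M_N^-$.
\end{itemize}
The second fact is compactness. Suppose that $v_n\to v$, and that the bases of the spaces $V^n$ converge to a basis of $V$.
\begin{itemize}
\item[(C)] Every sequence $u_n\in\G\cap(v_n+V^n)$ has a subsequence converging to a point of $\G\cap(v+V)$.
\end{itemize}
Indeed, if the coefficients of $u_n-v_n$ were unbounded, $E(u_n)$ would tend to $-\infty$ along a subsequence, contrary to Lemma~\ref{lem:levine}. The limit lies in $\G$ because $\G$ is closed.

\subsection{Induction on the number of bubbles}
For a Markov system $\varphi_1,\dots,\varphi_N$, define the open sets $\Omega_k=\M_0+V_k$. We use the conventions $V_0=\{0\}$ and $\M_0^\pm=\M_0$.

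\begin{prop}\label{prop:induction}
For every $N\geq1$ and every Markov system of length $N$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $v\in\Omega_N$, the slice $v+V_N$ contains exactly one point $\Gamma_N^\sigma(v)$ of each $\M_N^\sigma$. The maps $\Gamma_N^\sigma$ are continuous on $\Omega_N$.
\item For $v\in\Omega_N$, the set $\{s\in\R:v+s\varphi_N\in\Omega_{N-1}\}$ is a bounded open interval. For either sign $\tau$, the curve $s\mapsto\Gamma_{N-1}^\tau(v+s\varphi_N)$ extends continuously to the closed interval, and its two endpoints are $\Gamma_N^+(v)$ and $\Gamma_N^-(v)$.
\item $\M_N\subset\Omega_N$.
\end{enumerate}
\end{prop}

\begin{proof}
Statements (a) and (c) are trivial for $N=0$, with $\Gamma_0^\pm$ the identity of $\Omega_0=\M_0$. Assume that they hold for all Markov systems of length $N-1$.

\textbf{Step 1.} We prove (a) and (b). Let $v\in\Omega_N$. The set in (b) is open and nonempty; let $(s_-,s_+)$ be one of its components. The curve
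\[
 \gamma(s)=\Gamma_{N-1}^\tau(v+s\varphi_N)\in v+s\varphi_N+V_{N-1},\qquad s_-<s<s_+,
\]
lies in the compact set $\G_{N-1}\cap(v+V_N)$. Hence $s_\pm$ are finite, and $\gamma$ has limit points at both ends. A limit point at $s_\pm$ lies in $v+s_\pm\varphi_N+V_{N-1}$, which is disjoint from $\Omega_{N-1}$. By (c) for $N-1$, it is not in $\M_{N-1}$. By (R), it is in $\M_N$.

Limit points at different ends are distinct, and (R) allows at most one point of each $\M_N^\sigma$ in the slice. Therefore $\gamma$ converges at both ends, and its two limits are the unique points of $\M_N^+$ and $\M_N^-$ in $v+V_N$. These two points determine $s_\pm$, so there is only one component.

If $v_n\to v$ in $\Omega_N$, then by (C) every subsequence of $\Gamma_N^\sigma(v_n)$ has a limit point in $\G_N\cap(v+V_N)$. By (R) and Lemma~\ref{lem:sign}, this point is $\Gamma_N^\sigma(v)$. This proves continuity.

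\textbf{Step 2.} Let $\theta\mapsto u^\theta\in\M_N^\sigma$ be a continuous path, and let $V^\theta$ be the span of a Markov system of length $N$ depending continuously on $\theta\in[0,1]$. We claim that
\[
 \Theta=\{\theta\in[0,1]:(u^\theta+V^\theta)\cap\M_0\neq\emptyset\}
\]
is either empty or all of $[0,1]$. It is open because $\M_0$ is open.

Let $\theta_n\in\Theta$ and $\theta_n\to\theta$. By Lemma~\ref{lem:sign}, some ball $B(u^\theta,2\delta)$ is disjoint from $\M_N^{-\sigma}$. By Step~1, $u^{\theta_n}$ is joined to a point of $\M_N^{-\sigma}$ by an arc in $\G_{N-1}\cap(u^{\theta_n}+V^{\theta_n})$. For large $n$, this arc contains a point at distance exactly $\delta$ from $u^\theta$. By (C), we obtain
\[
 v\in\G_{N-1}\cap(u^\theta+V^\theta),\qquad\|v-u^\theta\|=\delta.
\]
By (R), $v\notin\G_{N+1}\cup\M_N^\sigma$. By the choice of $\delta$, $v\notin\M_N^{-\sigma}$. Hence $v\in\M_{N-1}$. By (c) for $N-1$, the slice $v+V^\theta=u^\theta+V^\theta$ meets $\M_0$. Thus $\Theta$ is closed.

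\textbf{Step 3.} We prove (c). Let $u_0\in\M_N^\sigma$. Choose $0\leq\psi\in C_c^\infty(0,\infty)$ with $N\|W-\psi\|\leq\delta_0/2$ and $\psi\not\equiv0$. By \eqref{tower}, for a large time $t_1$ the functions $\chi_j=\psi_{\lambda_j(t_1)}$ are supported in disjoint compact intervals $J_N<\dots<J_1$, and
\[
 \Big\|u(t_1)-\sigma\sum_{j=1}^N(-1)^{N-j}\chi_j\Big\|\leq\delta_0.
\]
So $u(t_1)+V'$ meets $\M_0$, where $V'=\operatorname{span}(\chi_1,\dots,\chi_N)$.

We now deform $V_N$ into $V'$. Choose $r_N<\dots<r_1$ such that evaluation at these points is injective on $V_N$. Choose a smooth nondecreasing map $g:(0,\infty)\to(0,\infty)$ that is the identity outside a compact set and equals $r_j$ on $J_j$. Consider the two families of operators
\[
 h\mapsto h\circ\big((1-\theta)\mathrm{id}+\theta g\big),\qquad h\mapsto\Big(1-\theta+\theta\sum_j\chi_j\Big)(h\circ g),\qquad0\leq\theta\leq1 .
\]
They are uniformly bounded on $X$ and strongly continuous in $\theta$. They do not increase the number of sign changes. They are injective on $V_N$: the first because the inner map is onto, and the second because of the choice of the $r_j$. Hence they send our Markov system to Markov systems. Taken in succession, they join the identity to $h\mapsto\sum_jh(r_j)\chi_j$, which maps $V_N$ onto $V'$.

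Thus $(u_0,V_N)$ is joined to $(u(t_1),V')$ by a path as in Step~2: first follow the flow, and then deform the space. It follows that $u_0+V_N$ meets $\M_0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:portrait} and~\ref{thm:slices}}
Parts (i) and (ii) of Theorem~\ref{thm:slices} follow from (R) and Proposition~\ref{prop:induction}(a),(c). Since $0\in\M_0$, every $\M_N^\sigma$ is nonempty. If $Y$ is a closed complement of $V_N$, then
\[
 \M_N^\sigma=\{y+(\Gamma_N^\sigma(y)-y):y\in\Omega_N\cap Y\}
\]
is the graph of a continuous $V_N$-valued map over an open subset of $Y$.

By Proposition~\ref{prop:induction}(b),(c), $\M_K\subset\overline{\M_{K-1}^\tau}$ for every $K\geq1$ and both signs $\tau$. By iteration, $\M_K\subset\overline{\M_N^\sigma}$ for $0\leq N<K$. Conversely, $\overline{\M_N^\sigma}\subset\G_N$ by \eqref{GN}, and for $N\geq1$ this closure is disjoint from $\M_N^{-\sigma}$ by Lemma~\ref{lem:sign}. Together with Section~\ref{sec:apriori}, this proves parts (i) and (iii) of Theorem~\ref{thm:portrait}.

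It remains to identify the topology of the strata. Let $\mathcal B_k=\Omega_k/V_k\subset X/V_k$. The quotient map restricts to a homeomorphism $\M_k^\sigma\to\mathcal B_k$, with inverse induced by $\Gamma_k^\sigma$. By Proposition~\ref{prop:induction}(b), the map
\[
 \mathcal B_k\times(0,1)\to\mathcal B_{k-1},\qquad(b,\theta)\mapsto(1-\theta)\Gamma_k^-(b)+\theta\Gamma_k^+(b)\pmod{V_{k-1}},
\]
is a homeomorphism that commutes with the projections to $\mathcal B_k$. Composing these maps, we obtain homeomorphisms
\begin{equation}\label{product}
 \M_k^\sigma\cong\mathcal B_N\times\R^{N-k},\qquad0\leq k\leq N,
\end{equation}
that commute with the projections to $\mathcal B_N$. Restricting to a fiber and using (C) proves Theorem~\ref{thm:slices}(iii).

Finally, $\M_0$ is contractible through the homotopy $(\theta,u_0)\mapsto u(\theta/(1-\theta))$, extended by $0$ at $\theta=1$. This homotopy is continuous at $\theta=1$ by the small data theory. By \eqref{product}, $\M_0\cong\M_N^\sigma\times\R^N$, so $\M_N^\sigma$ is contractible. \qed

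\section{Sharp thresholds without symmetry}\label{sec:nonradial}

In this section $d\geq3$, and no symmetry is assumed. We first determine when two stationary solutions can be ordered, by sliding with dilations.

\begin{lem}\label{lem:ordered}
If $Q\leq\tilde Q$ are distinct stationary solutions in $\dot H^1$, then $Q\leq0\leq\tilde Q$.
\end{lem}

\begin{proof}
For every $\mu>0$, we have $\int|Q_\mu|^pQ_\mu=\int|Q|^pQ<\int|\tilde Q|^p\tilde Q$, so $Q_\mu\neq\tilde Q$. If $Q_\mu\leq\tilde Q$, then $\tilde Q-Q_\mu$ is nonnegative, nonzero, and superharmonic. It is therefore bounded below by a positive multiple of $(1+|x|)^{2-d}$. The map $\mu\mapsto(1+|x|)^{d-2}Q_\mu$ is continuous into $L^\infty$. Hence $\{\mu>0:Q_\mu\leq\tilde Q\}$ is open and closed, and it contains $1$. Letting $\mu\to0$ in $\mu^{-a}Q(0)\leq\tilde Q(0)$ gives $Q(0)\leq0$. By translation, $Q\leq0$ everywhere. Applying this to $-\tilde Q\leq-Q$ gives $\tilde Q\geq0$.
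\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonradial}]
By comparison, $u^1\leq u^2\leq u^3$, and $u^2$ is global. The gaps $w^+=u^3-u^2$ and $w^-=u^2-u^1$ are nonnegative, nonzero supersolutions of the heat equation. For $Z=(t,x,\rho)$ with $t,\rho>0$, write
\[
 \langle h\rangle_Z=\rho^a\big(e^{\rho^2\Delta}h(t)\big)(x),\qquad\Pi(Z)=\langle w^+\rangle_Z\langle w^-\rangle_Z>0.
\]
By Lemma~\ref{lem:levine} and the first term in \eqref{apriori}, $\langle u^i\rangle_Z$ is bounded in $Z$. Hence $\Pi$ is bounded.

The refined Sobolev inequality \cite[Theorem~1]{Ledoux} states that
\[
 \int|h|^{p+1}\lesssim\|h\|^2\Big(\sup_{\rho>0}\rho^a\|e^{\rho^2\Delta}h\|_{L^\infty}\Big)^{p-1}.
\]
Fix $c_0>0$ so that $\int|h|^{p+1}\leq\frac12\|h\|^2$ whenever this supremum is at most $2c_0$. For a nonzero stationary solution, the supremum then exceeds $2c_0$. Call $Z$ \emph{active} if $|\langle u^2\rangle_Z|\geq c_0$.

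\textbf{Step 1.} We claim that there is $t_*$ such that, for every active $Z$ with time at least $t_*$, there is an active $Z'$ with a later time and $\Pi(Z')\geq2\Pi(Z)$.

Otherwise, take counterexamples $Z_n=(t_n,x_n,\rho_n)$ with $t_n\to\infty$, and rescale the three solutions as in Lemma~\ref{lem:limit}. Along a subsequence, they converge to stationary solutions $Q^1\leq Q^2\leq Q^3$. The first term in \eqref{apriori} controls the spatial tails, so Gaussian averages converge as well. In particular, $Q^2\neq0$. By Lemma~\ref{lem:ordered}, $Q^2=Q^3$ or $Q^2=Q^1$. By the symmetry $u\mapsto-u$, we may assume that $Q^2=Q^3=:Q$.

Choose $(y',\rho')$ with $(\rho')^a|e^{(\rho')^2\Delta}Q(y')|>2c_0$. For any fixed $S>2$, the point
\[
 Z_n'=(t_n+S\rho_n^2,\ x_n+\rho_ny',\ \rho_n\rho')
\]
is active for large $n$. Let $w_n^\pm$ be the rescaled gaps, and let $b_n^\pm=\langle w^\pm\rangle_{Z_n}=(e^\Delta w_n^\pm(0))(0)$. For $s\geq2$ and $|y|\leq R'$, comparison of heat kernels gives
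\begin{equation}\label{kernel}
 \big(e^{s\Delta}w_n^\pm(0)\big)(y)\gtrsim_{R'}s^{-d/2}b_n^\pm .
\end{equation}
Since $w_n^-$ is a supersolution, $\langle w^-\rangle_{Z_n'}\gtrsim S^{-d/2}b_n^-$. Here and below, implicit constants do not depend on $n$ or $S$.

The other gap solves $\partial_sw_n^+=\Delta w_n^++c_nw_n^+$, where $c_n\geq0$ and $c_n\to f'(Q)$ locally in measure. Take $R,e_0,\phi$ from \eqref{unstable} for $Q$. Let $h_n$ solve the Dirichlet problem on that annulus, with potential $\min\{c_n,\|f'(Q)\|_{L^\infty}\}$ and $h_n(2)=\phi$. By \eqref{kernel} and comparison, $w_n^+(s)\gtrsim b_n^+h_n(s)$ for $s\geq2$. The truncated potentials are bounded and converge in measure, so $h_n(S)\to e^{e_0(S-2)}\phi$ in $L^2$. Hence $\langle w^+\rangle_{Z_n'}\gtrsim e^{e_0S}b_n^+$ for large $n$, and
\[
 \Pi(Z_n')\gtrsim S^{-d/2}e^{e_0S}\,\Pi(Z_n).
\]
For large $S$, this contradicts the choice of $Z_n$.

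\textbf{Step 2.} Since $\Pi$ is positive and bounded, iterating Step~1 shows that there is no active point with time at least $t_*$. Thus $\int|u^2(t)|^{p+1}\leq\frac12\|u^2(t)\|^2$ for $t\geq t_*$, and \eqref{energy} shows that $u^2$ is bounded in $\dot H^1$. Now \eqref{virial} gives
\[
 \tfrac12y'\leq-\tfrac12\|u^2\|^2+C\eta,\qquad t\geq t_*,
\]
with $C$ independent of $\eta$. Since $y\geq0$ and $\eta$ is arbitrary, $\liminf_{t\to\infty}\|u^2(t)\|=0$. By the small data theory, $u^2$ dissipates.

Finally, the global data form a $G_\delta$ set and the dissipating data form an open set. Their difference is therefore a Borel set that meets each line in a fixed nonnegative direction in at most two points. It is meagre by the Kuratowski--Ulam theorem.
\end{proof}

\appendix
\section{Proof of the Harnack inequality}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:harnack}]
We maximize $|w|$ against a steep weight, of the kind used in Carleman estimates. An interior maximum will force too many oscillations.

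\textbf{Step 1.} Fix $(t_1,r_1)\in K'$ later than $K$, and let $(t_0,r_0)\in K$. Let $\gamma(t)$ be the affine function with $\gamma(t_i)=r_i$ for $i=0,1$. For a small $\delta>0$ depending only on $K$ and $K'$, set
\[
 h(s,x)=w\big(t,\gamma(t)+\delta x\big),\qquad t=t_0+\delta^2(s-1),\qquad(s,x)\in[0,S]\times[-1,1],
\]
where $S=1+(t_1-t_0)/\delta^2$. We choose $\delta$ so that this tube stays in a fixed compact subset of $(0,\infty)^2$ and its part $\{s\geq S-1\}$ lies in $K'$. Then
\begin{equation}\label{tube}
 h_s=h_{xx}+b_1h_x+b_0h,
\end{equation}
where $S$, $|b_0|$, and $|b_1|$ are bounded in terms of $d,M,K,K'$. Each $h(s,\cdot)$ has at most $n_0$ sign changes. For $\beta>1$, define
\[
 \Phi(s,x)=s^{\beta^2}(1-x^2)^\beta.
\]
We claim that, for some $\beta$ depending only on these bounds and on $n_0$, every maximum point of $\Phi|h|$ satisfies $s\geq S-1$, unless $h\equiv0$. This proves the lemma, since
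\[
 |w(t_0,r_0)|=\Phi(1,0)|h(1,0)|\leq S^{\beta^2}\sup_{K'}|w|.
\]

\textbf{Step 2.} Suppose that the claim fails. Then there are $\beta_k\to\infty$ and solutions $h_k$ of equations of the form \eqref{tube}, with uniform bounds, such that $\Phi_k|h_k|$ has a positive maximum at $(s_k,x_k)$, where $0<s_k\leq S_k-1$ and $|x_k|<1$. Set
\[
 \alpha_k=\partial_x\log\Phi_k(s_k,x_k)=-\frac{2\beta_kx_k}{1-x_k^2},\qquad\nu_k=\partial_s\log\Phi_k(s_k,x_k)=\frac{\beta_k^2}{s_k},
\]
and $\ell_k=(\alpha_k^2+\nu_k)^{-1/2}$. Since $s_k$ is bounded,
\begin{equation}\label{ell}
 \ell_k^2\leq s_k/\beta_k^2,\qquad\ell_k\lesssim(1-x_k^2)/\beta_k.
\end{equation}
Hence the domains of the functions
\[
 H_k(\tau,y)=\frac{h_k(s_k+\ell_k^2\tau,\,x_k+\ell_ky)}{h_k(s_k,x_k)}
\]
exhaust $\R^2$. By \eqref{ell}, the second-order terms in the expansion of $\log\Phi_k$ are $O(y^2/\beta_k+\tau^2/\beta_k^2)$ on compact sets of $(\tau,y)$. Maximality therefore gives
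\[
 |H_k(\tau,y)|\leq\exp\big(-\alpha_k\ell_ky-\nu_k\ell_k^2\tau+o(1)\big)
\]
locally uniformly. The lower-order coefficients in the equation for $H_k$ are $O(\ell_k)$. By interior estimates, a subsequence converges locally uniformly to a solution of $H_\tau=H_{yy}$ on $\R^2$ with
\[
 H(0,0)=1,\qquad|H(\tau,y)|\leq e^{-\alpha y-\nu\tau},\qquad\alpha^2+\nu=1.
\]
Moreover, $H(0,\cdot)$ has at most $n_0$ sign changes.

\textbf{Step 3.} The function $G=e^{\alpha y+\nu\tau}H$ is bounded and solves
\[
 G_\tau+2\alpha G_y=G_{yy}+G .
\]
The symbol $i\varpi+2i\alpha\xi+\xi^2-1$ vanishes only at the two points $(\varpi,\xi)=\pm(-2\alpha,1)$, so the Fourier transform of $G$ is supported at these points. Since $G$ is bounded and $G(0,0)=1$, it follows that
\[
 G(\tau,y)=\cos(y-2\alpha\tau)+B\sin(y-2\alpha\tau)
\]
for some $B\in\R$. Then $H(0,\cdot)$ changes sign infinitely often, a contradiction.
\end{proof}

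\end{document}
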